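\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\T{\mathbb{T}}
\def\supp{\operatorname{supp}}
\def\dive{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\inte{\operatorname{int}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Magnetic helicity and reconnection in ideal MHD]{Magnetic helicity and reconnection in H\"older continuous ideal MHD}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 76W05, 76B03}
\keywords{Ideal magnetohydrodynamics, magnetic helicity, reconnection, convex integration}

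\begin{abstract}
We show that two smooth states of ideal 3D MHD on the torus can be joined by a H\"older continuous weak solution if and only if they have the same magnetic helicity. Such solutions can therefore undo knots and links of field lines, take any smooth state to a Woltjer--Taylor state in finite time, and create any smooth field of zero helicity from zero data. The reconnection takes place at a Cantor set of times. It comes from a recursion which trades one change of the magnetic field for many smaller and weaker ones, and the momentum equation is then solved by convex integration. In 2D, by contrast, continuous weak solutions cannot reconnect.
\end{abstract}
\maketitle

\section{Introduction}
Ideal magnetohydrodynamics (MHD) describes an inviscid, perfectly conducting fluid and the magnetic field that it carries. On the torus $\T^3=\R^3/\Z^3$ the velocity $u$, the magnetic field $b$ and the total pressure $\Pi$ satisfy
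\begin{align}
&\partial_t u+\dive(u\otimes u-b\otimes b)+\nabla\Pi=0, \label{mom}\\
&\partial_t b+\curl(b\times u)=0, \label{ind}\\
&\dive u=\dive b=0,\qquad \int_{\T^3}u\,dx=\int_{\T^3}b\,dx=0. \label{div}
\end{align}
A \emph{weak solution} satisfies these equations as distributions. By a \emph{state} we mean a pair of smooth vector fields on $\T^3$ that satisfy \eqref{div}.

In a smooth solution $b$ is transported by the flow of $u$. Every knot and link of field lines is thus preserved, and so is the \emph{magnetic helicity}
\[H(b)=\int_{\T^3}\Psi\cdot b\,dx,\qquad \curl\Psi=b.\]
These invariants keep the magnetic energy away from zero. Arnold \cite{Arn} showed this for $H$, and Freedman and He \cite{FH} showed it for linked flux tubes even when $H=0$. The relaxation theory of Woltjer and Taylor \cite{Wol,Tay} rests on the hypothesis that turbulence preserves $H$ and destroys all the other invariants.

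The first half of this hypothesis is well understood. Helicity is conserved by weak solutions in $L^3$ (\cite{KL}, following \cite{CKS}). Faraco and Lindberg extended this to subsolutions and weak limits \cite{FL1} and to ideal limits of Leray--Hopf solutions \cite{FL2}. Below $L^3$ conservation can fail \cite{BBV,FLS2}.

The second half calls for a construction of solutions. The difficulty, identified in \cite{FL1}, is that even subsolutions obey the pointwise constraint that the electric and magnetic fields are orthogonal. Solutions with a symmetry which makes this constraint harmless were obtained in \cite{BLN,MNY}. Faraco, Lindberg and Sz\'ekelyhidi \cite{FLS1,FLS2} dealt with the constraint in the class of bounded, discontinuous solutions. Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP} constructed H\"older continuous solutions with non-zero helicity, and Giardi and Sz\'ekelyhidi \cite{GS1,GS2} reached every exponent below $1/3$. In these H\"older constructions the magnetic field is perturbed by Lie transport, which does not alter its topology, and the field of \cite{GS2} vanishes nowhere. Necessary conditions for a breakdown of flux freezing were given by Eyink and Aluie \cite{EA}, and the induction equation with rough velocities is studied in \cite{DFLM}. To our knowledge it has remained open whether a continuous weak solution can undo a link of flux tubes.

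We prove that it can, and that helicity is the only obstruction.

\begin{thm}\label{main}
There exists $\alpha>0$ with the following property. Let $(u_0,b_0)$ and $(u_1,b_1)$ be states and let $T>0$. A weak solution $(u,b,\Pi)\in C^\alpha(\T^3\times[0,T])$ of \eqref{mom}--\eqref{div} with
\[(u,b)(\cdot,0)=(u_0,b_0),\qquad (u,b)(\cdot,T)=(u_1,b_1)\]
exists if and only if $H(b_0)=H(b_1)$.
\end{thm}

Nothing is assumed about the field lines or the zeros of $b_0$ and $b_1$, and both states are attained exactly. Recall that among the fields of helicity $h$, the energy is minimised by the Woltjer--Taylor field
\[b^h(x)=\sqrt{2\pi\abs h}\,(\sin 2\pi x_3,\ \operatorname{sgn}(h)\cos 2\pi x_3,\ 0),\]
and that $(0,b^h)$ is a steady solution. By concatenating solutions we obtain the following.

\begin{cor}\label{cor}
Let $(u_0,b_0)$ be a state, $h=H(b_0)$ and $T>0$. There is a $C^\alpha$ weak solution which starts from $(u_0,b_0)$ and equals $(0,b^h)$ for all $t\ge T$. If $h=0$, there is a $C^\alpha$ weak solution on $\T^3\times\R$ which equals $(u_0,b_0)$ at $t=0$ and vanishes for $\abs t\ge T$.
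\end{cor}

For instance, three untwisted flux tubes forming the Borromean rings can appear and disappear in a H\"older continuous solution. So Arnold's energy bound holds in this class, while bounds of Freedman--He type do not.

The proof of Theorem \ref{main} uses no oscillations to solve \eqref{ind}. In \S\ref{sec:changes} we show that a helicity-preserving change of $b$ in a cube can be replaced by smooth isotopies and by changes of the same kind in much smaller cubes, where the field is at most half as strong. The essential point is that so many of the small changes can be made simultaneously that the velocities decrease as well. When this is iterated, all reconnection is pushed to zeros of $b$ and to a Cantor set of times. In each gap of the Cantor set $b$ moves by a smooth isotopy, and there we solve \eqref{mom} by a convex integration scheme given in \S\ref{sec:nash}. The pieces are assembled in \S\ref{sec:proof}.

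The mechanism needs three dimensions. In 2D the mean-square magnetic potential is conserved in the energy space \cite{FL1}, and continuous solutions are much more rigid than that. The proof of the following observation, given in \S\ref{sec:2D}, is short.

\begin{prop}\label{2D}
Let $u,b$ be continuous on $\T^2\times[0,T]$ and solve the 2D versions of \eqref{ind}--\eqref{div}. Let $\Psi$ be the stream function of $b$ with zero mean. Then for every $\varepsilon>0$ there is an area-preserving diffeomorphism $g$ of $\T^2$ such that $\abs{\Psi(g(x),T)-\Psi(x,0)}\le\varepsilon$ for all $x$.
\end{prop}

In particular, two magnetic islands separated by a non-zero amount of flux cannot merge.

We leave three questions open. The first is the range of $\alpha$: our exponent is very small, and Lipschitz solutions cannot reconnect. The second is whether reconnection is compatible with continuity and a local energy inequality. We claim no energy inequality here, and for smooth initial states weak--strong uniqueness excludes one in general. The third is whether continuous reconnecting solutions arise as ideal limits.

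\section{Background}

We identify vector potentials with $1$-forms and magnetic fields with $2$-forms. We write $\norm f_j$ for the largest supremum norm of the derivatives of $f$ of order at most $j$, in all the variables on which $f$ depends. Constants in $\lesssim$ and $O(\cdot)$ are absolute unless we say otherwise. Throughout,
\[Q=[-2,2]^3,\qquad Q_0=[-1,1]^3.\]

\subsection{Increments of helicity}
If $\dive b=0$ and $a$ is compactly supported or periodic, we put
\[\mathcal H(b;a)=\int a\cdot(2b+\curl a)\,dx .\]
If $b=dA$, this equals $\int\big((A+a)\wedge d(A+a)-A\wedge dA\big)$. On $\T^3$ it is therefore $H(b+\curl a)-H(b)$. It is invariant under diffeomorphisms that preserve volume and orientation, and
\begin{equation}\label{cocycle}
\mathcal H(b;a+a')=\mathcal H(b;a)+\mathcal H(b+\curl a;a').
\end{equation}

\begin{lem}\label{carrier}
Let $b_1,b_2$ be continuous fields on a cube $S$ of side $r$. There are $e^+,e^-\in C_c^\infty(\inte S;\R^3)$ with
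\[\int e^\pm\cdot b_1=\int e^\pm\cdot b_2=0,\qquad \int e^\pm\cdot\curl e^\pm=\pm1,\qquad \abs{\nabla^je^\pm}\lesssim r^{-1-j}\quad(j\le3).\]
\end{lem}

\begin{proof}
The field $e=\chi(x)(\sin x_3,\pm\cos x_3,0)$ satisfies $e\cdot\curl e=\pm\chi^2$. Place three normalised, rescaled copies of it in disjoint subcubes of $S$. Some combination of them with a unit vector of coefficients satisfies the two linear conditions.
\end{proof}

For $\tau\in\R$ we call $e[\tau]=\sqrt{\abs\tau}\,e^{\operatorname{sgn}\tau}$ a \emph{carrier} of charge $\tau$, orthogonal to $b_1$ and $b_2$. If $b$ is a linear combination of $b_1$ and $b_2$ on $S$, then $\mathcal H(b;e[\tau])=\tau$.

\subsection{Volume-preserving isotopies}

\begin{lem}\label{extension}
Let $P_1,\dots,P_n$ be disjoint smoothly embedded closed cubes in $\inte Q$. Let $g_i$ be embeddings of neighbourhoods of the $P_i$ into $\inte Q$ which preserve volume and orientation, and suppose that the sets $g_i(P_i)$ are disjoint. Then there is a compactly supported volume-preserving isotopy of $\inte Q$ from the identity to a map that equals $g_i$ on each $P_i$.
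\end{lem}

\begin{proof}
The disc theorem \cite[Chapter 8]{Hir} gives a compactly supported isotopy whose final map $g$ equals $g_i$ near $P_i$. The forms $g^*dx$ and $dx$ agree near the $P_i$ and near $\partial Q$, and they have the same integral over the connected set $Q\setminus\bigcup P_i$. Moser's argument \cite{Mos} thus deforms $g$, away from the $P_i$, into a volume-preserving map. The same argument with a parameter makes the whole isotopy volume-preserving without changing its endpoints.
\end{proof}

\subsection{The inverse divergence}
Let $\mathcal R$ be the Fourier multiplier of order $-1$ from \cite{DLS}. It maps a field $F$ of zero mean on $\T^3$ to a symmetric tensor with $\dive\mathcal RF=F$. For time-dependent $F$ put
\[\norm F_{-1}=\sup_t\,\sup\Big\{\int_{\T^3} F\cdot\varphi\,dx:\ \int_{\T^3}\varphi\,dx=0,\ \norm{\nabla\varphi}_{L^1}\le1\Big\}.\]
Then $\norm{\dive M}_{-1}\lesssim\norm M_0$ and $\norm F_{-1}\lesssim\norm F_0$. The kernel $K_j$ of the $j$th Littlewood--Paley piece of $\mathcal R$ satisfies $\norm{\nabla K_j}_{L^1}\lesssim1$ and $\norm{K_j}_{L^1}\lesssim2^{-j}$. Summing over $j$, we see that $\norm F_{-1}\le\eta$ implies
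\begin{equation}\label{R}
\norm{\mathcal RF}_0\lesssim\eta\log(2+\norm F_0/\eta),\qquad \norm{\mathcal RF}_1\lesssim\norm F_1 .
\end{equation}

\section{Local changes of the magnetic field}\label{sec:changes}

This section is concerned with the induction equation alone. All fields in it are smooth and time-independent, apart from the velocities of the isotopies.

\subsection{Changes, rounds and programs}

\begin{defin}
A \emph{change} of \emph{size} $\ell$ and \emph{amplitude} $\kappa$ replaces a divergence-free field $b$ on a cube $x_0+\ell Q$ by $b'=b+\curl a$, where
\[\supp a\subset x_0+\ell Q_0,\qquad \mathcal H(b;a)=0,\]
and where on the whole cube $x_0+\ell Q$ we have
\[\ell^j\abs{\nabla^jb},\ \ell^j\abs{\nabla^jb'},\ \ell^{j-1}\abs{\nabla^ja}\le\kappa\qquad(j=0,1,2).\]
A \emph{unit change} is a change on $Q$ of size $1$ and amplitude $1$. A \emph{round} is a finite, possibly empty, family of simultaneous changes of a common size and amplitude on cubes with disjoint interiors.
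\end{defin}

Note that the amplitude bounds the field itself, and not only its increment.

\begin{defin}
An \emph{isotopy step} replaces $b$ by its push-forward under the time-one flow of a divergence-free field $v\in C_c^\infty(\inte Q\times\,]0,1[\,;\R^3)$. A \emph{program} is a finite sequence of isotopy steps and rounds inside $Q$. A family of programs is \emph{uniform} if the number, order, sizes and amplitudes of the rounds are the same for all of them, and if all their velocities $v$ lie in one bounded subset of $C_c^\infty$.
\end{defin}

Programs on $\T^3$ are defined in the same way. Programs can be reversed, concatenated and rescaled, and their fields can be multiplied by a constant. After merging isotopy steps and inserting trivial ones, we may assume that isotopy steps and rounds alternate, with isotopy steps at both ends. In a uniform family of programs for unit changes, all intermediate fields are uniformly bounded in $C^2$.

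The goal of this section is the following.

\begin{prop}\label{recursion}
The unit changes can be carried out by a uniform family of programs whose rounds have amplitude $1/2$ and sizes $\ell_1,\dots,\ell_m$ with $\sum_i\ell_i\le1/8$.
\end{prop}

The bound on the amplitude will make $b$ continuous, and the bound on the total size will make $u$ continuous. We obtain the two bounds separately in Lemmas \ref{weak} and \ref{small}.

\subsection{Planar fields and Clebsch maps}
A field tangent to a family of planes becomes weak when the planes are shrunk and the transverse direction is stretched. The same principle underlies the relaxation of Zeldovich's field \cite[Chapter III]{AK}.

\begin{lem}\label{planar}
Let $\phi$ embed a neighbourhood of $Q$ into $\inte Q$ with constant Jacobian $J\in\,]0,1/64]$. Suppose that $b=b'$ outside $\phi(Q_0)$ and that
\[\phi^*b=d\psi\wedge dy_3,\qquad \phi^*b'=d\psi'\wedge dy_3,\qquad \supp(\psi'-\psi)\subset Q_0 .\]
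For every $\varepsilon>0$ there is a program from $b$ to $b'$ with five rounds of size and amplitude at most $\varepsilon$. Its sizes and isotopies depend only on $\phi,\psi,\psi'$ and $\varepsilon$.
\end{lem}

\begin{proof}
Choose $\chi\in C_c^\infty(]-1,1[)$ whose integer translates sum to $1$, and a large integer $N$. We add the functions $\chi(Ny_3-l)(\psi'-\psi)$, $\abs l\le N+1$, to $\psi$, one residue class of $l$ modulo $5$ at a time.

Within a class the plates $P_l=\phi(Q\cap\{\abs{Ny_3-l}\le2\})$ are disjoint. Put $\ell=(J/N)^{1/3}$. The map
\[\phi(y)\mapsto x_l+\ell\,(y_1,y_2,Ny_3-l)\]
preserves volume and sends $P_l$ onto the cube $x_l+\ell Q$. The plates have total volume at most $1$, so for large $N$ we can choose these cubes disjoint in $\inte Q$. Lemma \ref{extension} extends the maps to an isotopy step.

After this step the field in the $l$th cube is $(N\ell^2)^{-1}(\partial_2\tilde\psi,-\partial_1\tilde\psi,0)$. Here $\tilde\psi$ is the current stream function, written in the variables $(y_1,y_2,\zeta)$ with $\zeta=Ny_3-l$, and its $C^3$ norm is bounded independently of $N$. The potential to be added is
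\[a=\ell\,(N\ell^2)^{-1}\chi(\zeta)(\psi'-\psi)\,e_3 .\]
It is supported in $x_l+\ell Q_0$ and is pointwise orthogonal to the old and the new field, so the helicity increment vanishes. As $(N\ell^2)^{-1}=\ell/J$, these changes form a round whose size and amplitude tend to zero as $N\to\infty$. We perform the round and undo the isotopy.
\end{proof}

We apply this to fields given by spherical Clebsch variables \cite{KM,CKPS}. Let $\beta=\operatorname{Im}(\bar z_1dz_1+\bar z_2dz_2)$ on $S^3\subset\C^2$, and let $\pi\colon S^3\to S^2$ be the Hopf map. Then $d\beta=\pi^*\sigma$ for an area form $\sigma$, and $\int_{S^3}\beta\wedge d\beta=4\pi^2$. If two maps $s,s'$ from a cube $K$ to $S^3$ agree near $\partial K$, then
\[\deg(s,s')=\frac1{4\pi^2}\int_K\big(s'^*(\beta\wedge d\beta)-s^*(\beta\wedge d\beta)\big)\]
is an integer. By Hopf's theorem it vanishes exactly when the maps are homotopic relative to a neighbourhood of $\partial K$.

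We call $s$ \emph{regular} if $d(\pi\circ s)\ne0$ everywhere on $K$. The excluded $1$-jets have codimension $6$. By the jet transversality theorem, regularity is thus generic both for maps and for one-parameter families of maps.

\begin{lem}\label{clebsch}
Let $U\subset\inte Q$ be a neighbourhood of a cube $K$. Let $s,s'\colon U\to S^3$ be regular on $K$, agree outside a compact subset of $\inte K$, and satisfy $\deg(s,s')=0$. Suppose that $b=b'$ outside $K$, and that $b=\rho^2s^*d\beta$ and $b'=\rho^2s'^*d\beta$ on $U$ for some $\rho>0$. For every $\varepsilon>0$ there is a program from $b$ to $b'$ whose rounds have amplitude and total size at most $\varepsilon$. Its sizes and isotopies depend only on $U,s,s',\rho$ and $\varepsilon$.
\end{lem}

\begin{proof}
By the remarks above there is a smooth homotopy $\Phi_t\colon U\to S^2$ from $\pi\circ s$ to $\pi\circ s'$ which is constant outside a compact subset of $\inte K$ and satisfies $d\Phi_t\neq0$ on $K$.

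Given $t$ and $x\in K$, choose coordinates $(p,q)$ near $\Phi_t(x)$ with $\rho^2\sigma=dp\wedge dq$. After a linear change, both $p\circ\Ph_t$ and $q\circ\Phi_t$ have non-zero differential at $x$. Up to an affine change, such a function is the third coordinate of a chart $\phi$ as in Lemma \ref{planar}. Indeed, we complete it to a coordinate system, replace the first coordinate by a primitive of the volume density, and dilate. By compactness there is $r>0$, independent of $t$ and $x$, such that these charts can be chosen with $B(x,r)\subset\phi(Q_0)$ and $\phi(Q)\subset U$. The same holds for all maps that are sufficiently $C^3$-close to $\Phi_t$.

Cover $K$ by finitely many balls $B(x,r)$ and take a subordinate partition of unity. Using it together with a fine partition of $[0,1]$, we pass from $\Phi_0$ to $\Phi_1$ through finitely many maps. Each of them is $C^3$-close to some $\Phi_t$, and two consecutive ones differ in one ball only. Write their components there as $(p,q)$ and $(p',q')$. Lemma \ref{planar} applies to both of the steps
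\[dp\wedge dq\ \longrightarrow\ dp'\wedge dq\ \longrightarrow\ dp'\wedge dq' .\]
There are finitely many steps in all, and we make each one sufficiently small.
\end{proof}

\subsection{Reduction of the amplitude}
Here we do not count the rounds.

\begin{lem}\label{weak}
For every $\kappa>0$, the unit changes can be carried out by a uniform family of programs whose rounds have amplitude $\kappa$. Furthermore, the magnetic fields of any two states with the same helicity are joined by a program on $\T^3$ whose rounds have amplitude $1$.
\end{lem}

\begin{proof}
Let $b'=b+\curl a$ be a unit change and put $h=\int a\cdot\curl a$, so that $2\int a\cdot b=-h$. Take carriers in $Q_0$ orthogonal to $b$ and $b'$, and set
\[a_s=sa+e[s(1-s)h],\qquad 0\le s\le1 .\]
Then $\mathcal H(b;a_s)=-sh+s^2h+s(1-s)h=0$. The paths $a_s$ and $\curl a_s$ are bounded and $\frac12$-H\"older continuous in $C^2$, with absolute constants.

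Let $r>0$ be small. Take a partition of unity $(\chi_j)$ on $Q_0$ subordinate to cubes $S_j$ of side $r$, listed so that consecutive cubes intersect. We go from $a_s$ to $a_{s+1/n}$ by adding the pieces $\chi_j(a_{s+1/n}-a_s)$ one at a time. The helicity error after the $j$th piece tends to zero as $n\to\infty$, uniformly in the given change, and it vanishes after the last piece. We cancel it by a carrier in $S_j$ orthogonal to the current field, and we remove this carrier when the next piece is added.

By \eqref{cocycle}, we have split the change into finitely many steps with zero helicity increment. The potential of each step is supported in a cube of side $3r$, and the potential and its curl tend to zero in $C^2$ as $n\to\infty$. For $n$ large, depending on $r$, all intermediate fields are bounded in $C^2$ by an absolute constant.

Consider one step, with current field $\tilde b$ and with its cube centred at $x_0$. Let $L$ be the symmetric matrix with eigenvalue $\varepsilon$ on a line containing $\tilde b(x_0)$ and eigenvalue $\varepsilon^{-1/2}$ on the orthogonal plane. Put $\ell=3r\varepsilon^{-1/2}$. By cutting off a vector potential of the linear field $(\log L)(x-x_0)$, we obtain an isotopy step with two properties. It is supported within distance $C(\varepsilon)r$ of $x_0$, and its final map equals $x_0+L(x-x_0)$ on the preimage of $x_0+\ell Q$. It moves the support of the potential into $x_0+\ell Q_0$. On $x_0+\ell Q$ the field becomes
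\[L\,\tilde b\big(x_0+L^{-1}(x-x_0)\big)=\varepsilon\,\tilde b(x_0)+E(x),\qquad \ell^j\abs{\nabla^jE}\le C(\varepsilon)r\quad(j\le2).\]
Choose first $\varepsilon$, then $r$, and then $n$. The step has now become a change of size $\ell$ and amplitude $\kappa$. We perform it and undo the isotopy. The parameters depend on $\kappa$ only, and the isotopies are conjugate to each other by rigid motions, so the family is uniform.

On $\T^3$ we run the same argument with $a$ equal to the difference of the two vector potentials. The constants then depend on the fields.
\end{proof}

\subsection{Reduction of the size}
We now give up the gain in amplitude and control the number of rounds instead. The idea is to replace $b$ and $b'$ by nearby Clebsch fields, which Lemma \ref{clebsch} joins at negligible cost.

\begin{lem}\label{small}
There are absolute constants $C_0$ and $m_0$ with the following property. For every $\rho\in\,]0,1/100]$, the unit changes can be carried out by a uniform family of programs that have $m_0$ rounds of size $2\rho$ and amplitude $C_0$, and whose remaining rounds have amplitude $1/2$ and total size at most $1/16$.
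\end{lem}

\begin{proof}
Let $b'=b+\curl a$ be a unit change. The potentials $A(x)=\int_0^1t\,b(tx)\times x\,dt$ and $A'=A+a$ are bounded in $C^2$. We perform each construction for both of them, and we mark the objects associated with $A'$ by a prime. Implicit constants do not depend on $\rho$.

The points $c\in\rho\Z^3\cap[-1.9,1.9]^3$ will be called \emph{cells}. We put
\[K_c=c+\tfrac\rho2Q_0,\qquad S_c=c+\tfrac\rho4Q_0 .\]

\smallskip\noindent\emph{Step 1: a Clebsch map that approximates $A$.}
Let $0\le\eta_c\le1$ be standard cutoffs at scale $\rho$, equal to $1$ on $K_c$ and supported in $\inte(c+\rho Q_0)$. With vectors $p_c\in\C^2$, $\abs{p_c}\le1$, to be chosen, set
\[\varphi_c(x)=\rho^{-2}A(c)\cdot(x-c),\qquad z=\sum_c\eta_c\,e^{i\varphi_c}p_c .\]
For neighbouring cells $c,\tilde c$ we have $\abs{\nabla(\varphi_c-\varphi_{\tilde c})}\lesssim\rho^{-1}$. Hence
\begin{equation}\label{gauge}
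\abs{\nabla^j(e^{-i\varphi_c}z)}\lesssim\rho^{-j}\quad\text{on }K_c\qquad(j\le3),
\end{equation}
and the same holds for every partial sum of $z$.

We make $\abs z\gtrsim1$ by a simple case of Donaldson's colouring argument \cite{Don}. Colour the cells by their eight classes modulo $2\rho$, and choose the $p_c$ one colour at a time. Let $c$ have colour $i$, and let $z_{<i}$ be the sum over the earlier colours. By \eqref{gauge}, the set $-(e^{-i\varphi_c}z_{<i})(K_c)\subset\R^4$ is the image of a unit cube under a map with bounded Lipschitz constant. Its $\delta$-neighbourhood therefore has volume $O(\delta)$ for $\delta\le 1$. Given $\varepsilon_i\le1$, we can thus choose $\abs{p_c}\le\varepsilon_i$ at distance at least $c_1\varepsilon_i^4$ from this set, where $c_1\in\,]0,1[$ is absolute. Take $\varepsilon_1=1$ and $\varepsilon_{i+1}=c_1\varepsilon_i^4/16$. At most one cutoff of each colour is non-zero at any point, so the later colours leave $\abs z\ge c_1\varepsilon_i^4/2$ on $K_c$.

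Put $s=z/\abs z$ on $[-1.8,1.8]^3$. Since $s^*\beta=d\varphi_c+(e^{-i\varphi_c}s)^*\beta$, the bound \eqref{gauge} gives
\begin{equation}\label{approx}
\abs{\nabla^j(\rho^2s^*\beta-A)}\lesssim\rho^{1-j},\qquad \abs{\nabla^j(\rho^2s^*d\beta-b)}\lesssim\rho^{-j}\qquad(j\le2).
\end{equation}
We choose the $p_c$ by the same rule for $A$ and $A'$. Each $p_c$ depends only on the potential in $c+7\rho Q_0$, and so $s=s'$ outside $[-1.1,1.1]^3$.

\smallskip\noindent\emph{Step 2: balancing the helicity.}
Fix $\chi\in C_c^\infty(]-1.8,1.8[^3)$ with $\chi=1$ on $[-1.6,1.6]^3$. Fix also a standard partition of unity $(\vartheta_c)$ at scale $\rho$, with $\vartheta_c=1$ on $S_c$ and $\supp\vartheta_c\subset\inte(c+\frac{3\rho}4Q_0)$. Put
\[f=\chi\,(\rho^2s^*\beta-A),\qquad f_c=\vartheta_cf,\qquad h_c=\int f_c\cdot(2b+\curl f).\]
Then $\sum_ch_c=\mathcal H(b;f)$, and $\abs{h_c}\lesssim\rho^4$ by \eqref{approx}.

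Call the cells in $[-1.4,1.4]^3$ \emph{inner} and the others \emph{outer}. Let $K$ be the convex hull of the cubes $S_c$ of the inner cells. List the inner cells as $c_1,\dots,c_J$ so that consecutive ones are adjacent and $c_J$ is adjacent to an outer cell $c_{J+1}$.

Regard $S^3$ as the unit quaternions, with complex scalars acting on the left. For each $n\in\Z$ fix a smooth map $q_n\colon\R^3\to S^3$ of degree $n$ which equals $1$ outside a compact subset of $\inte\frac14Q_0$. Let $c$ be an inner cell, and multiply $s$ on the right by $q_n((x-c)/\rho)$. This changes $s$ only inside $S_c$. There $\tilde A=A+f$ equals $\rho^2s^*\beta$, and the integrand of $h_c$ is
\[\tilde A\wedge d\tilde A-A\wedge dA+d(A\wedge\tilde A).\]
Hence $h_c$ increases by exactly $4\pi^2\rho^4n$, and no other $h_{\tilde c}$ changes. Doing this successively for $c_1,\dots,c_J$, we arrange that
\[r_i:=h_{c_1}+\dots+h_{c_i}\in[0,4\pi^2\rho^4[\qquad(1\le i\le J).\]
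The integers $n$ that we use are bounded, and right multiplication commutes with $e^{-i\varphi_c}$. Thus \eqref{approx} persists. We treat $s'$ in the same way.

The maps $s$ and $s'$ agree outside a fixed compact subset of $\inte K$. For an outer cell $\vartheta_c$ vanishes on $K$, so $f_c'=f_c$ and $h_c'=h_c$. Moreover, $A'+f'=A+f$ outside $K$. Since $\mathcal H(b;a)=0$, it follows that
\begin{equation}\label{degree}
r_J'-r_J=\mathcal H(b';f')-\mathcal H(b;f)=4\pi^2\rho^4\deg(s,s').
\end{equation}
Consequently $\deg(s,s')=0$.

\smallskip\noindent\emph{Step 3: reduction to finitely many maps.}
The pair $(s,s')$ is determined by finitely many bounded parameters. For fixed $\rho$, the pairs that arise from unit changes therefore form a precompact set in $C^3$. Take a finite net in this set, and perturb each of its pairs so that both maps are regular on $K$. We do so first for both maps simultaneously near $\partial K$ and then separately inside, so that they still agree outside a compact subset of $\inte K$.

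Replace $(s,s')$ by a nearby pair from this finite list, and redefine $f,f_c,h_c,r_i$ and their primed versions accordingly. If the net is fine enough and the perturbations are small enough, we retain \eqref{approx}, the bounds $\abs{r_i},\abs{r_i'}\lesssim\rho^4$ and the equality $\deg(s,s')=0$. The identity \eqref{degree} still holds, and it now gives $r_J'=r_J$.

\smallskip\noindent\emph{Step 4: the rounds of size $2\rho$.}
In each $S_c$ choose carriers $e_c[\cdot]$ orthogonal to $b$ and $\curl f_c$. For the outer cells we use the same carriers for $b$ and for $b'$. Given a set $\mathcal S$ of cells and charges $\tau_c$, consider the potential
\[g=\sum_{c\in\mathcal S}f_c+\sum_ce_c[\tau_c].\]
Since $f_{\tilde c}=0$ on $S_c$ for $\tilde c\ne c$, we have
\[\mathcal H(b;g)=\sum_{c\in\mathcal S}h_c(\mathcal S)+\sum_c\tau_c,\qquad h_c(\mathcal S):=\int f_c\cdot\Big(2b+\sum_{\tilde c\in\mathcal S}\curl f_{\tilde c}\Big).\]
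We use two operations, neither of which alters this quantity.

First we start from $\mathcal S=\emptyset$ and add all the cells to $\mathcal S$, always keeping $\tau_c=-h_c(\mathcal S)$ for $c\in\mathcal S$ and $\tau_c=0$ otherwise. At the end $\tau_c=-h_c$ for all $c$. Then, for each $i\le J$, we increase $\tau_{c_i}$ by $r_i$ and decrease $\tau_{c_{i+1}}$ by $r_i$.

An operation at the cell $c$ alters $g$ only in $c+2\rho Q_0$. All charges remain $O(\rho^4)$, in whatever order the operations of each kind are performed. By \eqref{approx}, Lemma \ref{carrier} and \eqref{cocycle}, each operation is thus a change on $c+2\rho Q$ whose amplitude is bounded by an absolute constant $C_0$. Cells that are congruent modulo $8\rho$ can be treated simultaneously, so $2\cdot8^3$ rounds suffice. They lead from $b$ to a field $\hat b$. Similarly, $2\cdot8^3$ rounds lead from $b'$ to a field $\hat b'$.

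\smallskip\noindent\emph{Step 5: conclusion.}
The final charge of $c_i$ is $-h_{c_i}+r_i-r_{i-1}=0$ for $i\le J$, where $r_0=0$. The final charges of the outer cells are the same for $\hat b$ and $\hat b'$, because $h_c=h_c'$ there and $r_J=r_J'$. The cubes $S_c$ of the outer cells lie at distance at least $\rho/2$ from $K$. Hence $\hat b=\hat b'$ outside $K$, and on the $\rho/4$-neighbourhood of $K$ we have $\hat b=\rho^2s^*d\beta$ and $\hat b'=\rho^2s'^*d\beta$.

Let $n_0$ be the number of pairs in the list of Step 3. Lemma \ref{clebsch}, with $\varepsilon=1/(16n_0)$, gives a program from $\hat b$ to $\hat b'$ whose sizes and isotopies depend only on the pair. To make the family uniform, we concatenate the lists of sizes of all $n_0$ pairs and leave the unused rounds empty. We finish by going from $\hat b'$ back to $b'$. This proves the lemma with $m_0=4\cdot8^3$.
\end{proof}

\subsection{Completion of the proof of Proposition \ref{recursion}}
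Apply Lemma \ref{weak} with $\kappa=1/(2C_0)$, and let $m_1$ be the resulting number of rounds. Their sizes are at most $1$. Now choose $\rho\le1/100$ with $2\rho\,m_0m_1\le1/16$, and take the programs of Lemma \ref{small}. In each of the $m_0$ rounds of size $2\rho$, replace every change by the rescaled program of Lemma \ref{weak}. By uniformity these programs can be run simultaneously in all cubes of the round. This produces $m_0m_1$ rounds of amplitude $1/2$ and size at most $2\rho$. The total size of all the rounds is then at most $1/8$. \qed

\section{From subsolutions to H\"older continuous solutions}\label{sec:nash}

\subsection{Subsolutions}
Let $I$ be an interval. A \emph{subsolution} on $\T^3\times I$ is a smooth triple $(u,b,R)$, with $R$ symmetric, which satisfies \eqref{ind}, \eqref{div} and, for some $\Pi$,
\[\partial_tu+\dive(u\otimes u-b\otimes b+R)+\nabla\Pi=0 .\]
Thus only the momentum equation is relaxed.

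\begin{prop}\label{nash}
There are absolute constants $P,\Lambda_0,\alpha_0>0$ with the following property. Let $\Lambda\ge\Lambda_0$ be an integer and let $\Lambda^{-1}\le\delta\le\Lambda$. Let $(u,b,R)$ be a subsolution with
\[\norm u_2,\ \norm b_2,\ \norm R_1\le\Lambda,\qquad \norm R_0\le\delta,\]
such that $R=0$ within distance $\Lambda^{-1}$ of the endpoints of $I$. Then there is a weak solution $(U,B)$ of \eqref{mom}--\eqref{div} which equals $(u,b)$ near the endpoints and satisfies
\[\norm{(U-u,B-b)}_{C^\alpha}\lesssim1+\delta^{(1-\alpha)/2}\Lambda^{\alpha P}\qquad(0<\alpha\le\alpha_0).\]
\end{prop}

The scheme is of Nash type \cite{Nash,DLS}. The idea of perturbing by volume-preserving diffeomorphisms, with phases that are almost constant along $b$, is taken from \cite{EPP}. Thin disjoint pipes were introduced in \cite{DS}, and choosing their positions so that they avoid each other is as in \cite{BMNV}. We include a proof because we need the quantitative form above.

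\subsection{Removal of one primitive stress}

\begin{lem}\label{step}
There is an absolute integer $P_1$ such that the following holds for all sufficiently large integers $\Lambda$. Let $u,b$ be smooth solutions of \eqref{ind}--\eqref{div} and let $\zeta$ be a unit vector. Let $\gamma$ be a smooth function that vanishes within distance $\Lambda^{-1}$ of the endpoints of $I$, and suppose that $\norm u_2,\norm b_2,\norm\gamma_1\le\Lambda$. Then there are smooth solutions $u',b'$ of \eqref{ind}--\eqref{div} and a smooth symmetric tensor $S$ such that
\[\partial_tu'+\dive(u'\otimes u'-b'\otimes b'+S)=\partial_tu+\dive(u\otimes u-b\otimes b+\gamma^2\zeta\otimes\zeta)\]
and
\begin{gather*}
\norm{u'-u}_0\lesssim\norm\gamma_0+\Lambda^{-1},\qquad \norm{b'-b}_0,\ \norm S_0\le\Lambda^{-1},\\
\norm{u'}_2,\ \norm{b'}_2,\ \norm S_1\le\Lambda^{P_1}.
\end{gather*}
Furthermore, $(u',b',S)=(u,b,0)$ at all times whose distance from the time support of $\gamma$ exceeds $\Lambda^{-2}$.
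\end{lem}

\begin{proof}
We use the parameters
\[\varepsilon=\Lambda^{-5},\qquad \ell=\Lambda^{-20},\qquad \mu=\Lambda^{30},\qquad \lambda=\omega/\varepsilon,\]
where $\omega$ is a large power of $\Lambda$. A term is called \emph{negligible} if it is $O(\Lambda^C/\omega)$ with $C$ absolute and independent of the choice of $\omega$. We fix the power so that all negligible terms below are $O(\Lambda^{-20})$.

\smallskip\noindent\emph{Step 1: pipes.}
Take a standard partition $\sum_n\chi_n^2=1$ of space-time. Here $\chi_n$ is supported in the open cube of side $2\ell$ centred at a point $(x_n,t_n)$ of the lattice $\ell\Z^4$. Let $u_n,b_n,\gamma_n$ be the values of $u,b,\gamma$ at this point, and discard the indices with $\gamma_n=0$. Choose a unit vector $k_n$ orthogonal to $\zeta$ and to $b_n$. On $\supp\chi_n$ we then have
\begin{equation}\label{frozen}
\abs{u-u_n}+\abs{\gamma-\gamma_n}+\abs{k_n\cdot b}\lesssim\Lambda\ell .
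\end{equation}

Identify $\zeta^\perp$ with $\R^2$. Let $h$ be the $\Z^2$-periodisation of a smooth radial function supported in the disc of radius $1/50$. We normalise it so that the square of each unit directional derivative has mean $2$. Write $X_n=x-x_n-(t-t_n)u_n$, let $X_n^\perp$ be its projection to $\zeta^\perp$, and set
\[V_n=k_n\times\nabla\big(\mu^{-1}\gamma_n\chi_n\,h(\mu X_n^\perp-y_n)\big),\qquad \theta_n=\lambda\,k_n\cdot X_n+\omega t .\]

We choose the shifts $y_n\in\R^2/\Z^2$ one at a time so that the $V_n$ have disjoint supports. To see that this is possible, note that $\mu(X_n^\perp-X_{n'}^\perp)$ varies by $O(\mu\Lambda\ell^2)=O(\Lambda^{-9})$ on the overlap of two cubes. So each of the at most $80$ neighbours of $n$ excludes a set of shifts of area at most $\pi(3/50)^2$, and $80\pi(3/50)^2<1$.

Since $k_n$ and $\nabla h$ lie in $\zeta^\perp$, we have
\begin{equation}\label{V}
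V_n=\gamma_n\chi_n\,g_n\,\zeta+O(\Lambda/(\mu\ell)),
\end{equation}
where $g_n$ is a unit directional derivative of $h$ evaluated at $\mu X_n^\perp-y_n$.

\smallskip\noindent\emph{Step 2: the diffeomorphisms.}
As $\dive V_n=0$ and $V_n\cdot k_n=0$, the field $\omega^{-1}\sum_n\sin\theta_n\,V_n$ is divergence-free. For each fixed $t$ take its time-one flow. This defines a diffeomorphism $\Phi$ of space-time that preserves time and volume. Define $u'$ and $b'$ by
\[\partial_t+u'\cdot\nabla=\Phi_*(\partial_t+u\cdot\nabla),\qquad b'=\Phi_*b .\]
These fields are divergence-free. Equation \eqref{ind} says that $\partial_t+u\cdot\nabla$ and $b\cdot\nabla$ commute, so it is preserved. The increments $w=u'-u=\sum_nw_n$ and $b'-b$ are sums of divergence-free fields supported in the sets $\supp V_n$, and hence have zero mean. The $C^3$ norms of $\Phi^{\pm1}$ are bounded by a power of $\Lambda$. The same is therefore true of $\norm{u'}_2$ and $\norm{b'}_2$.

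Let $\phi^\tau$ be the flow of $V_n$ at frozen $t$. It preserves $\theta_n$, so on $\supp V_n$ we have $\Phi=\phi^\tau$ with $\tau=\omega^{-1}\sin\theta_n$. For a space-time vector field $Y$, the chain rule gives
\[\Phi_*Y=\phi^\tau_*Y+\big((Y\tau)\circ\Phi^{-1}\big)V_n,\]
where in the first term $\tau$ is frozen at its value at the point considered. Taylor's formula in $\tau$ now yields
\begin{align}
w_n&=\cos\theta_n\,G_n+\omega^{-1}r_n(x,t,\theta_n),\qquad G_n=\big(1+\varepsilon^{-1}k_n\cdot(u-u_n)\big)V_n, \label{w}\\
b'-b&=\sum_n\varepsilon^{-1}(k_n\cdot b)\cos\theta_n\,V_n+\text{negligible}. \notag
\end{align}
The function $r_n(x,t,\theta)$ and its first derivatives in $(x,t)$ at fixed $\theta$ are $O(\Lambda^C)$. Indeed, they involve only $\phi^\tau$, $V_n$, $\varepsilon^{-1}$ and at most two derivatives of $u$. Likewise $\norm{G_n}_2=O(\Lambda^C)$. By \eqref{frozen} and \eqref{V},
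\begin{equation}\label{increments}
w_n=\gamma_n\chi_ng_n\cos\theta_n\,\zeta+O(\Lambda^{-9}),\qquad b'-b=O(\Lambda^{-13}).
\end{equation}
This gives the asserted bounds on the increments.

\smallskip\noindent\emph{Step 3: the new stress.}
Let $\Gamma=\sum_n\gamma_n^2\chi_n^2$, and put
\begin{align*}
F&=\partial_tw+\dive\big(u'\otimes u'-u\otimes u-b'\otimes b'+b\otimes b-\Gamma\,\zeta\otimes\zeta\big),\\
S&=(\gamma^2-\Gamma)\,\zeta\otimes\zeta-\mathcal RF .
\end{align*}
The required equation then holds. We have $\norm{\gamma^2-\Gamma}_0\lesssim\Lambda^2\ell$, and $\norm{\gamma^2-\Gamma}_1$ and $\norm F_1$ are bounded by a power of $\Lambda$. By \eqref{R}, it remains to prove that $\norm F_{-1}\lesssim\Lambda^{-4}$.

The magnetic terms contribute $O(\Lambda^{-12})$ by \eqref{increments}.

For the terms that are linear in $w$, put $E_n=\partial_t+(u_n-\varepsilon k_n)\cdot\nabla$. Since $\dive w_n=0$ and $\abs{w_n}\lesssim\Lambda$, the bound \eqref{frozen} gives
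\[\partial_tw_n+\dive(w_n\otimes u+u\otimes w_n)=E_nw_n+\dive O(\varepsilon\Lambda+\Lambda^2\ell).\]
By the choice of $\lambda$ we have $E_n\theta_n=0$. Hence \eqref{w} shows that $E_nw_n$ equals $\cos\theta_n\,E_nG_n$ up to a negligible term. Moreover,
\[\cos\theta_n\,E_nG_n=k_n\cdot\nabla\big(\lambda^{-1}\sin\theta_n\,E_nG_n\big)-\lambda^{-1}\sin\theta_n\;k_n\cdot\nabla E_nG_n ,\]
which is the divergence of a negligible term plus a negligible term. So the linear terms contribute $O(\Lambda^{-4})$.

Finally, the $w_n$ have disjoint supports, so \eqref{increments} gives
\[w\otimes w-\Gamma\,\zeta\otimes\zeta=\sum_n\gamma_n^2\chi_n^2\Big[\big(\tfrac12g_n^2-1\big)+\tfrac12g_n^2\cos2\theta_n\Big]\zeta\otimes\zeta+O(\Lambda^{-8}).\]
The bracket is constant in the direction $\zeta$. The divergence of the $n$th term is thus the bracket times $\xi_n=\zeta\,\zeta\cdot\nabla(\gamma_n^2\chi_n^2)$, where $\abs{\nabla^j\xi_n}\lesssim\Lambda^2\ell^{-1-j}$ for $j\le3$. The part containing $\cos2\theta_n$ is handled by one integration by parts, as above. The function $\frac12g_n^2-1$ is $\mu^{-1}$-periodic with zero mean. Three integrations by parts give
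\[\big(\tfrac12g_n^2-1\big)\xi_n=\dive O\big(\Lambda^2(\mu\ell)^{-1}\big)+O\big(\Lambda^2\mu^{-3}\ell^{-4}\big),\]
and both bounds equal $\Lambda^{-8}$. All terms indexed by $n$ are supported in $\supp\chi_n$, and these sets have bounded overlap. This completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{nash}}
Let $\zeta_1,\dots,\zeta_6$ be the vectors $(e_i\pm e_j)/\sqrt2$, $i<j$. The tensors $\zeta_j\otimes\zeta_j$ form a basis of the symmetric matrices, and their sum is $2\operatorname{Id}$. Write $R=\sum_jL_j(R)\,\zeta_j\otimes\zeta_j$, and fix $C_1\ge1$ with $\abs{L_j(R)}\le C_1\abs R$. Let $\varphi(t)$ be a standard cutoff which equals $1$ on the time support of $R$ and vanishes at distance $\Lambda^{-2}$ from it. The functions $\gamma_j=\varphi\,(2C_1\delta+L_j(R))^{1/2}$ satisfy
\[\sum_j\gamma_j^2\,\zeta_j\otimes\zeta_j=R+4C_1\delta\varphi^2\operatorname{Id},\qquad \norm{\gamma_j}_0\lesssim\delta^{1/2},\qquad \norm{\gamma_j}_1\le\Lambda^3 .\]
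The added multiple of the identity has zero divergence.

Apply Lemma \ref{step} six times, with the parameters $\Lambda^3,\Lambda^{3P_1},\dots,\Lambda^{3P_1^5}$, and put $P=3P_1^6+1$. We obtain a subsolution $(u',b',R')$ with
\[\norm{(u'-u,b'-b)}_0\lesssim\delta^{1/2},\qquad \norm{R'}_0\le\Lambda^{-1},\qquad \norm{u'}_2,\ \norm{b'}_2,\ \norm{R'}_1\le\Lambda^P .\]
It equals $(u,b,0)$ at distance more than $2\Lambda^{-2}$ from the time support of $R$.

We iterate this with $\Lambda^{(q)}=\Lambda^{P^q}$, $\delta_0=\delta$ and $\delta_{q+1}=1/\Lambda^{(q)}$. In total the time support grows by less than $\Lambda^{-1}/2$. By interpolation, the $q$th increment has $C^\alpha$ norm
\[O\big(\delta_q^{(1-\alpha)/2}(\Lambda^{(q+1)})^\alpha\big).\]
For $q=0$ this is the term in the statement. For $q\ge1$ and $\alpha\le\alpha_0:=1/(8P^2)$ it is $O((\Lambda^{(q-1)})^{-1/4})$, and these bounds have a bounded sum. The stresses tend to zero uniformly, so the limit $(U,B)$ is a weak solution. \qed

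\section{Proof of Theorem \ref{main}}\label{sec:proof}

Necessity follows from the conservation of helicity by $L^3$ solutions \cite[Theorem 1.3]{FL1}, because $H(b(\cdot,t))$ is continuous in $t$. For sufficiency we may assume by scaling that $T=1$. In this section implicit constants may depend on the two states, whereas $\Lambda_*\ge2$ denotes a sufficiently large absolute constant.

\subsection{Reduction to Alfv\'enic states}
Every state of the form $(b,b)$ is a steady solution. We first join $(u_0,b_0)$ to such a state.

Let $(u^*,b^*,\Pi^*)$ be the local smooth solution with data $(u_0,b_0)$ (see \cite{Sch}), defined on $[0,t_0]$ with $t_0<1/8$. Let $\varphi(t)$ equal $1$ near $0$ and vanish for $t\ge t_0$. Let $b$ be the field $b_0$ transported by $\varphi u^*$. For $t\ge t_0$ it equals a fixed field $b^-$, and $H(b^-)=H(b_0)$. Let $\tilde\varphi(t)$ vanish for $t\le t_0$ and equal $1$ near $1/4$, and put $u=\varphi u^*+\tilde\varphi\,b^-$.

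Then \eqref{ind}--\eqref{div} hold. With the pressure $\varphi\Pi^*$, the left-hand side $F$ of \eqref{mom} vanishes near $t=0$ and $t=1/4$. Proposition \ref{nash}, applied to $(u,b,-\mathcal RF)$, gives a $C^{\alpha_0}$ solution on $[0,1/4]$ from $(u_0,b_0)$ to $(b^-,b^-)$.

Reversing time, we get a solution on $[3/4,1]$ from a state $(b^+,b^+)$ to $(u_1,b_1)$, with $H(b^+)=H(b_1)=H(b^-)$. It remains to join $(b^-,b^-)$ to $(b^+,b^+)$ on $[1/4,3/4]$.

\subsection{The Cantor set of reconnection times}
Lemma \ref{weak} gives a program from $b^-$ to $b^+$ whose rounds have amplitude $1$. Divide $]1/4,3/4[$ into consecutive intervals, open ones for the isotopy steps and closed ones for the rounds. The open intervals are called \emph{gaps}. The closed ones are the \emph{blocks} of generation $0$.

Suppose that a block $J$ of generation $k$ carries a round of size $\ell_J$ and amplitude $2^{-k}$, which leads from a smooth field $b_J^-$ to a smooth field $b_J^+$. Apply Proposition \ref{recursion} simultaneously in all cubes of this round. We obtain a program from $b_J^-$ to $b_J^+$ whose $i$th round has size $\ell_i\ell_J$ and amplitude $2^{-k-1}$. To this round we assign a closed subinterval of $J$ of length $4\ell_i\abs J$, which is a block of generation $k+1$. These blocks take up at most half of $J$. The rest is divided equally among the $m+1$ isotopy steps, which gives the gaps of generation $k$.

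By induction, the blocks $J$ of generation $k$ satisfy
\begin{equation}\label{blocks}
\ell_J\lesssim4^{-k}\abs J,\qquad \ell_J,\ \abs J\gtrsim\Lambda_*^{-k},\qquad \sum_J\abs J\le2^{-k}.
\end{equation}
Every intermediate field of the program for $J$ equals $b_J^-$ outside the cubes of the round. Inside them, its derivatives of order $j\le2$ are $O(2^{-k}\ell_J^{-j})$.

On each gap $I$ let $v$ be the velocity of its isotopy step, rescaled to $I$, and let $b$ be the field transported by $v$. If $I\subset J$ has generation $k$, then uniformity and \eqref{blocks} give, after enlarging $\Lambda_*$,
\begin{equation}\label{gaps}
\norm v_0\lesssim4^{-k},\quad \ell_J\norm{\partial_tv}_0\lesssim16^{-k},\quad \norm b_0\lesssim1,\quad \norm v_2+\norm b_2\lesssim\Lambda_*^k .
\end{equation}
Moreover, $v$ vanishes within a fixed fraction of $\abs I$ of the endpoints of $I$.

Let $b^{(k)}$ equal $b$ outside the blocks of generation $k$. On each such block $J$, let it interpolate linearly in time between $b_J^-$ and $b_J^+$. Then $b^{(k)}$ has Lipschitz constant $O(\Lambda_*^k)$, and $\norm{b^{(k+1)}-b^{(k)}}_0\lesssim2^{-k}$. So $b$ extends to a $C^\alpha$ field on $\T^3\times[1/4,3/4]$ whenever $\Lambda_*^\alpha<2^{1-\alpha}$.

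\subsection{Completion of the proof}
On a gap $I$ put $u=b+v$. Since $b\times u=b\times v$, the pair $(u,b)$ solves \eqref{ind}--\eqref{div}. The point of this choice is that the Maxwell stress cancels:
\[F:=\partial_tu+\dive(u\otimes u-b\otimes b)=\partial_tv-\curl(b\times v)+\dive(v\otimes b+b\otimes v+v\otimes v).\]

Let $I\subset J$ have generation $k$. The field $\partial_tv$ is supported in the cubes of the round and has zero mean on each of them. The Poincar\'e inequality on these cubes gives $\norm{\partial_tv}_{-1}\lesssim\ell_J\norm{\partial_tv}_0$. Hence $\norm F_{-1}\lesssim4^{-k}$ by \eqref{gaps}. After a further enlargement of $\Lambda_*$, \eqref{R} shows that $R=-\mathcal RF$ satisfies
\[\norm R_0\lesssim(k+1)4^{-k}\lesssim2^{-k},\qquad \norm R_1\lesssim\Lambda_*^k .\]
It also vanishes outside the time support of $v$. We apply Proposition \ref{nash} to $(u,b,R)$, with $\delta$ comparable to $2^{-k}$ and $\Lambda$ comparable to $\Lambda_*^k$. This gives a weak solution $(U_I,B_I)$ on $\T^3\times I$ which equals $(b,b)$ near the endpoints of $I$. The finitely many initial gaps are treated in the same way.

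Fix an absolute $\alpha\in\,]0,\alpha_0]$ with $\Lambda_*^{\alpha P}<2^{(1-\alpha)/2}$. By Proposition \ref{nash} and \eqref{gaps}, the fields $(U_I-b,B_I-b)$ are bounded in $C^\alpha$, uniformly in $I$. They have disjoint time supports. Define $(U,B)=(U_I,B_I)$ on each gap $I$, and $(U,B)=(b,b)$ at all other times. Then $(U,B)\in C^\alpha(\T^3\times[1/4,3/4])$. It satisfies \eqref{div}, and it has the required values at $t=1/4$ and $t=3/4$.

We check that the equations hold across the Cantor set. Let $\varphi$ be a smooth test field, divergence-free in the case of \eqref{mom}. Outside the blocks of generation $k$ there are only finitely many gaps, and on each of them the weak formulation holds with boundary terms. Consider a block $J=[t^-,t^+]$ of generation $k$. The space-time integrals over $J$ are $O(\abs J)$. At the times $t^\pm$ we have $U=B=b_J^\pm$, and $b_J^+-b_J^-$ is the curl of a field bounded by $2^{-k}\ell_J$. By \eqref{blocks}, therefore,
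\[\int_{\T^3}b_J^+\cdot\varphi(\cdot,t^+)\,dx-\int_{\T^3}b_J^-\cdot\varphi(\cdot,t^-)\,dx=O(\abs J),\]
with constants depending on $\varphi$. The total error in the weak formulation is thus $O(\sum_J\abs J)=O(2^{-k})$. Since $k$ is arbitrary, it is zero.

We concatenate $(U,B)$ with the solutions on $[0,1/4]$ and $[3/4,1]$. The pressure $\Pi=(-\Delta)^{-1}\dive\dive(U\otimes U-B\otimes B)$ is H\"older continuous in space and time with every exponent below $\alpha$, by Schauder estimates and interpolation. Replacing $\alpha$ by $\alpha/2$ finishes the proof. \qed

\section{Proof of Proposition \ref{2D}}\label{sec:2D}
In 2D the induction equation reads $\partial_t\Psi+u\cdot\nabla\Psi=0$ (see \cite[Lemma 2.2]{FL1}). Since $u$ and $b$ are continuous, $\Psi$ is of class $C^1$. Let $v$ be a smooth divergence-free field with $T\norm{u-v}_0\norm b_0\le\varepsilon$, and let $g_t$ be its flow. Then
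\[\Big|\frac{d}{dt}\Psi(g_t(x),t)\Big|=\big|((v-u)\cdot\nabla\Psi)(g_t(x),t)\big|\le\varepsilon/T,\]
so $g=g_T$ has the required property. \qed

The argument works because the 2D potential is a scalar, so that a uniformly small error is not amplified by the flow. In 3D the potential is a $1$-form and is amplified by stretching. The third direction is also what Lemma \ref{planar} uses to weaken a planar field.

\end{document}
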